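\documentclass[reqno]{amsproc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[numbers]{natbib}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\eps{\varepsilon}
\def\one{\mathbf{1}}
\def\cE{\mathcal{E}}
\def\cT{\mathcal{T}}
\def\cA{\mathcal{A}}
\def\cZ{\mathcal{Z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\emp}{emp}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}
\title[Exponentially many equilibria in random networks]{Exponentially many equilibria in random neural networks and Lotka--Volterra systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

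\begin{abstract}
Large systems with random non-reciprocal couplings are predicted to have exponentially many equilibria once the couplings exceed an instability threshold. For the two standard examples, recurrent neural networks and Lotka--Volterra ecosystems, the prediction rests on computations of the mean number of equilibria and on the replica method. We prove it for typical realizations of independent Gaussian couplings. The equilibria whose coordinates follow an unstable solution of the mean-field equation number $e^{n(\Theta+o(1))}$ with probability tending to one, for an explicit $\Theta>0$. The proof disintegrates the coupling matrix over affine fibers and weights each equilibrium by the inverse of the resulting determinant tilt. The weighted count has a log-normal limit. The result applies to the $\tanh$ network for every gain $\sigma>1$, which is sharp, and to Lotka--Volterra systems for every $\sigma>\sqrt2$ in the phase of bounded abundances given by the cavity method.
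\end{abstract}
\maketitle
\tableofcontents

\section{Introduction to random networks and their equilibria}

Let $J\in\R^{n\times n}$ have iid $N(0,\sigma^2/n)$ entries, let $b\in\R$, and let $\varphi:\R\to\R$ act on vectors coordinatewise. We study the set
\begin{equation}\label{equilibria}
\cE=\bigl\{z\in\R^n:\ z=b\one+J\varphi(z)\bigr\}
\end{equation}
of equilibria of the system
\begin{equation}\label{dynamics}
\dot z=-z+b\one+J\varphi(z),
\end{equation}
as $n\to\infty$ with $(\sigma,b,\varphi)$ fixed. The function $\varphi$ is always Lipschitz, and outside a finite set $K$ it is $C^2$ with bounded second derivative. We set $\varphi'=0$ on $K$.

The choice $\varphi=\tanh$, $b=0$ gives the neural network of Sompolinsky, Crisanti and Sommers \cite{SCS}, for which chaos is predicted when $\sigma>1$. The choice $\varphi(t)=t_+$ gives, after a rescaling, the uninvadable equilibria of a random Lotka--Volterra ecosystem. There a phase with multiple equilibria is predicted when $\sigma>\sqrt2$ \cite{Rieger,Bunin,RosPRL}. In both models the question is whether, beyond the threshold, a typical matrix $J$ has exponentially many equilibria.

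\subsection{Annealed and quenched complexity}
Wainrib and Touboul \cite{WT} proposed that the transition to chaos in the neural network coincides with an exponential growth of $|\cE|$. Their evidence, and the finer calculation in \cite{Stubenrauch}, comes from the Kac--Rice formula for $\E|\cE|$. The exponent of this mean is called the annealed complexity. By Markov's inequality it bounds the typical, or quenched, exponent from above. It gives no lower bound, since the mean may be carried by rare matrices.

Ros, Roy, Biroli, Bunin and Turner \cite{RosPRL,RosJPA} found by a replica calculation that rare matrices do carry the mean in the Lotka--Volterra model. They predict a smaller quenched exponent, still positive for every $\sigma>\sqrt2$. They also observed that the cavity solution continues to describe one family of equilibria beyond the threshold, and that the two exponents agree on this family. The physics literature on these counts remains active; see \cite{LouisSarrola,Lacroix}.

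Mathematical results on exponentially many equilibria have mostly concerned rotationally invariant Gaussian vector fields. The mean count is computed in \cite{FK,BFK}. For spherical models, concentration is obtained by the second moment method in \cite{Subag} for gradient fields and in \cite{Kivimae} for non-gradient fields. The field \eqref{dynamics} has no such invariance. For Lotka--Volterra systems with iid couplings, \cite{CMN} proves uniqueness of the equilibrium for $\sigma<1/\sqrt2$; see also the survey \cite{Survey}. We know of no earlier proof, for either model and any value of $\sigma$, that the typical number of equilibria is exponential.

\subsection{Mean-field equations}
If $\varphi(z)$ were independent of $J$, with $\|\varphi(z)\|^2=nq$, the coordinates of $b\one+J\varphi(z)$ would be $N(b,\sigma^2q)$. With $G\sim N(0,1)$, this suggests the equation
\begin{equation}\label{mean_field}
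q=F(q),\qquad F(q)\coloneqq\E\bigl[\varphi(b+\sigma\sqrt q\,G)^2\bigr].
\end{equation}
Given a solution $q>0$, let $\nu=N(b,\sigma^2q)$ and $Z\sim\nu$. Differentiation gives $F'(q)=\E[\varphi(Z)\varphi'(Z)(Z-b)]/q$.

\begin{assumption}\label{assumption}
The number $q>0$ solves \eqref{mean_field}, $F'(q)\ne1$, and
$$\chi\coloneqq\sigma^2\,\E[\varphi'(Z)^2]>1 .$$
\end{assumption}

The inequality $\chi>1$ is the usual instability criterion for the mean-field solution. It is equivalent to the positivity of
\begin{equation}\label{Theta}
\Theta\coloneqq\frac12\max_{\tau\ge0}\Bigl\{\E\log\bigl(1+\tau\sigma^2\varphi'(Z)^2\bigr)-\tau\Bigr\}.
\end{equation}
A second equation describes pairs of equilibria. For $a\in[-q,q]$ let $\psi(a)=\E[\varphi(Z)\varphi(Z')]$, where $(Z,Z')$ is Gaussian with marginals $\nu$ and covariance $\sigma^2a$. Gaussian integration by parts gives $\psi'(a)=\sigma^2\E[\varphi'(Z)\varphi'(Z')]$.

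\begin{lemma}\label{lemma:psi}
Under Assumption~\ref{assumption}, $\psi$ has exactly one fixed point $a_*$ in $(-q,q)$. It satisfies $a_*\ge0$ and $\lambda\coloneqq\psi'(a_*)\in[0,1)$. The sequence $a_0=0$, $a_{t+1}=\psi(a_t)$ converges to $a_*$, and it is strictly increasing if $a_*>0$.
\end{lemma}
\begin{proof}
Let $(c_k)_{k\ge0}$ be the coefficients of $\varphi(b+\sigma\sqrt q\,\cdot)$ in the orthonormal Hermite basis. Then $\psi(qr)=\sum_kc_k^2r^k$, $\sum_kc_k^2=q$ and $\sum_kkc_k^2=q\chi$. Since $\chi>1$, some $c_k$ with $k\ge2$ is nonzero. Hence $\psi$ is strictly increasing and strictly convex on $[0,q]$, with $\psi(0)\ge0$, $\psi(q)=q$ and slope $\chi>1$ at $q$. This gives the claims on $[0,q)$. For $r\in(-1,0)$ we have $\psi(qr)-qr=\sum_kc_k^2(r^k-r)>0$.
\end{proof}

\subsection{Counting the mean-field equilibria}
Write $\emp(z)$ for the empirical law of the coordinates of $z$, and $W_2$ for the quadratic Wasserstein distance. Define
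$$
\cT(\delta)=\{z:W_2(\emp(z),\nu)\le\delta\},\qquad
D_z=\diag(\varphi'(z)),\qquad M_z=I_n-JD_z .
$$

\begin{theorem}\label{thm:count}
Let Assumption~\ref{assumption} hold. For every $\eps>0$ there is $\delta_0>0$ such that, for every fixed $\delta\in(0,\delta_0]$,
$$
\P\Bigl(e^{n(\Theta-\eps)}\le|\cE\cap\cT(\delta)|\le e^{n(\Theta+\eps)}\Bigr)\to1 .
$$
\end{theorem}

The lower bound will be deduced from a limit theorem at constant order.

\begin{theorem}\label{thm:lognormal}
Let Assumption~\ref{assumption} hold, and let $V=-\log(1-\lambda)$. Then
$$
|1-F'(q)|\sum_{z\in\cE\cap\cT(1/\log n)}\frac1{|\det M_z|}
\ \longrightarrow\ \exp\bigl(\sqrt V\,G-V/2\bigr)
$$
in distribution.
\end{theorem}

The proof also shows that many of the equilibria are far apart, and that many are saddles.

\begin{corollary}\label{cor:geometry}
Let Assumption~\ref{assumption} hold and let $\eps>0$. There is $c>0$ such that, with probability tending to one:
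\begin{enumerate}
\item[(i)] $\cE$ has a subset of size at least $e^{cn}$ in which any two distinct points satisfy $|\varphi(z)^T\varphi(z')/n-a_*|\le\eps$;
\item[(ii)] for at least $e^{n(\Theta-\eps)}$ points $z\in\cE$, the Jacobian $-M_z$ of \eqref{dynamics} has at least $cn$ eigenvalues with positive real part.
\end{enumerate}
In both statements the points can be taken in $\cT(1/\log n)$.
\end{corollary}

Sections~\ref{sec:neural} and~\ref{sec:LV} verify Assumption~\ref{assumption} for the two models, at every $\sigma$ above the respective threshold. Theorem~\ref{thm:count} identifies the exponent of the equilibria with empirical law $\nu$. For the whole set $\cE$ it gives a lower bound. We do not determine the exponent of $|\cE|$, which for Lotka--Volterra systems is predicted to be larger than $\Theta$ \cite{RosPRL}.

\subsection{From a determinant tilt to a count}
Our starting point is the analysis of approximate leave-one-out cross-validation by Bellec \cite{Bellec}, which builds on the affine fibers of \cite{CM}. Two facts are established there for a convex M-estimator. Given the fitted quantities, the Gaussian design follows the Gaussian law on an affine fiber, tilted by a Jacobian determinant. Moreover, the logarithm of this determinant has a gradient bounded independently of the dimension.

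In \cite{Bellec} the solution is unique and the tilt is a correction to be controlled. Here the size of the tilt will turn out to be the number of solutions. Giving each equilibrium the weight $1/|\det M_z|$ cancels the tilt. The first two moments of the weighted count become integrals of Gaussian densities whose parameters depend on the point of evaluation. We show that both are of order one, and no variational problem has to be solved. The gradient bound, applied to a regularized determinant, shows that the tilt is typically $e^{n\Theta+o(n)}$. A sum of order one with terms of size $e^{-n\Theta}$ must have about $e^{n\Theta}$ terms.

The two moments give this conclusion with probability at least $1-\lambda-o(1)$. To reach probability $1-o(1)$, we show that short cycles of $J$ explain all the remaining variance. This is the small subgraph conditioning method \cite{RW,Janson}; cycles play the same role in the dense models of \cite{ALR,ALS}. When $a_*>0$ the cycles have to be weighted by the output of an iterative scheme, and we condition on that scheme as in \cite{Bolthausen,DS}.

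\subsection{Notation}
The symbol $\|\cdot\|$ stands for the Euclidean norm of a vector and the operator norm of a matrix. The $k$-th largest singular value of $A$ is $s_k(A)$, with $s_k(A)=0$ if $k$ exceeds the size of $A$. The standard Gaussian density on $\R^n$ is $\gamma_n$, and inside a probability $\xi$ is a vector with this density. We write $\emp(z,z')$ for the empirical law of the pairs $(z_i,z_i')$. Constants $c,C>0$ do not depend on $n$ and may change from line to line.

We often use the following fact. If laws converge in $W_2$, then so do the integrals of any function that has at most quadratic growth and is continuous almost everywhere for the limit law.

\section{One equilibrium and its determinant tilt}\label{sec:tilt}

Assumption~\ref{assumption} is not needed for Lemma~\ref{lemma:det2} and Proposition~\ref{prop:upper} below. For $z$ with $\varphi(z)\ne0$, put
$$
v=\frac{\varphi(z)}{\|\varphi(z)\|},\qquad u=\frac{z-b\one}{\|\varphi(z)\|},\qquad
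\Pi=I_n-vv^T,\qquad s(z)=\frac{\sigma\|\varphi(z)\|}{\sqrt n}.
$$
The point $z$ is an equilibrium exactly when $J$ lies in the affine fiber $\{Jv=u\}$. The Gaussian law $\P_z$ on this fiber is the law of
\begin{equation}\label{fiber_law}
J=uv^T+J'\Pi,
\end{equation}
where $J'$ has iid $N(0,\sigma^2/n)$ entries. The density of $J\varphi(z)$ at $z-b\one$ under the original law is
$$p(z)=s(z)^{-n}\gamma_n\bigl((z-b\one)/s(z)\bigr).$$
Lemma~\ref{lemma:disintegration} gives, for every Borel function $h\ge0$,
\begin{equation}\label{disintegration}
\E\sum_{z\in\cE,\ \varphi(z)\ne0}h(z,J)=\int p(z)\,\E_z\bigl[h(z,J)\,|\det M_z|\bigr]\,dz .
\end{equation}
To measure the tilt, define for $D=\diag(d_1,\dots,d_n)$
$$
\Theta(D)=\frac12\max_{\tau\ge0}g_D(\tau),\qquad g_D(\tau)=\frac1n\sum_{i=1}^n\log(1+\tau\sigma^2d_i^2)-\tau .
$$
Since $-1\le g_D'(\tau)\le1/\tau-1$, the maximum is attained in $[0,1]$. It follows that $\Theta(D_z)\to\Theta$ whenever $\emp(z)\to\nu$.

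\begin{lemma}\label{lemma:det2}
For deterministic diagonal $D$,
$$e^{2n\Theta(D)}\le\E[\det(I_n-JD)^2]\le(2n+2)e^{2n\Theta(D)}.$$
Furthermore, $\E_z[(\det M_z)^2]\le(1+n\|u\|^2/\sigma^2)\,\E[\det(I_n-JD_z)^2]$.
\end{lemma}
\begin{proof}
The principal minors of $J$ are orthogonal in $L^2$, and a minor of size $k$ has second moment $k!(\sigma^2/n)^k$. Writing $k!=\int_0^\infty t^ke^{-t}dt$ and $t=n\tau$, we get
$$\E[\det(I_n-JD)^2]=n\int_0^\infty e^{ng_D(\tau)}\,d\tau .$$
The first claim follows from $g_D'\ge-1$ everywhere and $g_D'\le-1/2$ on $[2,\infty)$.

For the second claim, $\det(I_n-J'\Pi D_z-wv^TD_z)$ is an affine function $A_0+A_1^Tw$ of $w$, with coefficients determined by $J'\Pi$. The law $\P_z$ corresponds to $w=u$. The original law corresponds to an independent $w\sim N(0,\sigma^2I_n/n)$, which gives the second moment $\E[A_0^2+\sigma^2\|A_1\|^2/n]$. The Cauchy--Schwarz inequality concludes.
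\end{proof}

\begin{proposition}\label{prop:upper}
Let $A$ be a Borel set on which $e^{-n^2}\le s(z)\le e^{n^2}$. Then
\begin{multline*}
\E\bigl[|\cE\cap A|\,;\ \|J\|\le4\sigma\bigr]\\
\le Cn^5\ \sup_{z\in A}e^{n\Theta(D_z)}\ \sup_{s>0}\P\Bigl(b\one+s\xi\in A,\ |s(b\one+s\xi)-s|\le\frac sn\Bigr).
\end{multline*}
\end{proposition}
\begin{proof}
If $\|J\|\le4\sigma$, every equilibrium has $\|u\|\le4\sigma$, that is, $\|z-b\one\|\le4\sqrt n\,s(z)$. For such $z$, Lemma~\ref{lemma:det2} gives $\E_z|\det M_z|\le Cne^{n\Theta(D_z)}$. Insert this in \eqref{disintegration}, and bound the integral of $p$ by Lemma~\ref{lemma:freezing} with $y=0$ and $\hat\alpha=1$.
\end{proof}

Since $\|J\|\to2\sigma$ in probability, the choice $A=\cT(\delta)$ and Markov's inequality prove the upper bound in Theorem~\ref{thm:count}.

\section{Beyond the upper bound: results for deterministic weights}\label{sec:proba}

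The lower bound needs two results in which the diagonal matrix is deterministic. The first says that the second moment in Lemma~\ref{lemma:det2} reflects the typical size of the determinant. Its proof uses the identity \cite[Lemma A.4]{TV}
\begin{equation}\label{negative_moment}
\sum_{k=1}^m s_k(T)^{-2}=\sum_{i=1}^m\Delta_i^{-2},
\end{equation}
where $T$ has $m$ linearly independent rows and $\Delta_i$ is the distance from row $i$ to the span of the other rows. If $T$ is a deterministic matrix minus a square submatrix of $J$, then $\P(\Delta_i\le t)\le Ct\sqrt n$. Hence \eqref{negative_moment} gives
\begin{equation}\label{small_ball}
\P(\|T^{-1}\|>t)\le Cn^2/t .
\end{equation}

\begin{proposition}\label{prop:det}
Let $L,\eps>0$. Uniformly over deterministic diagonal $D$ with $\|D\|\le L$,
$$\P\bigl(|\det(I_n-JD)|\ge e^{n(\Theta(D)-\eps)}\bigr)\to1 .$$
\end{proposition}
\begin{proof}
Let $M=I_n-JD$, $\eta\in(0,1)$ and $f=\log\det(MM^T+\eta^2I_n)$. We first argue as in \cite[Lemma A.2]{Bellec}. The gradient of $f$ in $M$ is $2(MM^T+\eta^2I_n)^{-1}M$, whose singular values are at most $1/\eta$. So $f$ is $(\sigma L/\eta)$-Lipschitz in the standard Gaussian matrix $\sqrt nJ/\sigma$. Gaussian concentration \cite[Theorems 3.20 and 5.5]{BLM} bounds both $\Var f$ and $\log\E e^f-\E f$ by $(\sigma L/\eta)^2$. As $e^f\ge(\det M)^2$, Lemma~\ref{lemma:det2} gives, for fixed $\eta$,
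\begin{equation}\label{regularized}
f\ge2n\Theta(D)-O_P(1).
\end{equation}
It remains to bound
\begin{equation}\label{gap}
f-2\log|\det M|=\sum_{k=1}^n\log\bigl(1+\eta^2s_k(M^{-1})^2\bigr).
\end{equation}

Split the indices into block $0$, where $|d_i|\le1/(6\sigma)$, and block $1$. Condition on $J_{00},J_{01},J_{10}$, whose norms are at most $3\sigma$ with probability tending to one. Then $\|M_{00}^{-1}\|\le2$. The Schur complement of $M_{00}$ is $TD_{11}$, where $T$ is a fixed matrix minus $J_{11}$. Since $\|D_{11}^{-1}\|\le6\sigma$, block inversion gives $s_k(M^{-1})\le2+Cs_k(T^{-1})$.

Let $k\ge4$ be at most the size of $T$, and delete $j=\lfloor k/2\rfloor$ rows of $T$. In the remaining matrix each $\Delta_i^2$ stochastically dominates $\sigma^2/n$ times a chi-square variable with $j+1$ degrees of freedom. The sum \eqref{negative_moment} for this matrix thus has expectation at most $n^2/(\sigma^2(j-1))$. By interlacing, the same sum is at least $(k-j)s_k(T^{-1})^2$. Hence $s_k(M^{-1})^2$ has conditional expectation at most $Cn^2/k^2$ for all $4\le k\le n$.

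By Jensen's inequality, the terms $k\ge4$ of \eqref{gap} have total conditional expectation at most
$$\int_0^\infty\log(1+C\eta^2n^2/x^2)\,dx\le C\eta n.$$
The first three terms are $O_P(\log n)$ by \eqref{small_ball}. So \eqref{gap} exceeds $\eps n$ with probability at most $C\eta/\eps+o(1)$. Combine this with \eqref{regularized}, and let $n\to\infty$ and then $\eta\to0$.
\end{proof}

The second result concerns the sums over directed cycles
$$
Y_\ell(A)=\frac1\ell\sum_{i_1,\dots,i_\ell\text{ distinct}}A_{i_1i_2}A_{i_2i_3}\cdots A_{i_\ell i_1},\qquad\ell\ge1 .
$$

\begin{proposition}\label{prop:cycles}
Consider deterministic sequences of diagonal matrices $D$ of bounded norm, orthogonal projections $P$ of bounded rank, and vectors $\bar u,\bar v$ of bounded norm. Assume that
$$\sigma^2\tr[D^2]/n\to\lambda_0,\qquad \bar v^TD\bar u\to\tau_0,\qquad\max_i|\bar v_i|\to0 .$$
Let $A=(J(I_n-P)+\bar u\bar v^T)D$. For each fixed $k$, the vector $(Y_\ell(A))_{\ell\le k}$ converges in distribution to a vector of independent $N(\tau_0^\ell/\ell,\lambda_0^\ell/\ell)$ variables.
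\end{proposition}
\begin{proof}
We start with $Y_\ell(JD)$, whose variance tends to $\lambda_0^\ell/\ell$. A mixed moment is a sum over tuples of cycles of some total length $m$. Each term is $O(n^{-m/2})$, and it vanishes unless every edge is used an even number of times. In that case the union of the cycles has at most $m/2$ edges. Every vertex has an outgoing edge, so there are at most $m/2$ vertices. Only tuples with exactly $m/2$ vertices contribute to the limit. In these, each vertex has one outgoing edge and each edge is used twice, so the cycles form disjoint pairs of equal cycles. This gives the moments of independent $N(0,\lambda_0^\ell/\ell)$ variables.

Next, expand $Y_\ell((J+\bar u\bar v^T)D)$ in the entries of $J$. The constant term tends to $\tau_0^\ell/\ell$, because $\sum_i(\bar u_i\bar v_i)^2\to0$. A monomial of degree $j$ with $0<j<\ell$ corresponds to $r\ge1$ disjoint paths. Its coefficient is at most $C$ times the product over these paths of $|\bar v_{\rm start}\bar u_{\rm end}|$. The paths have $j-r$ interior vertices, and distinct monomials are orthogonal. These terms therefore have total variance $O(n^{-j}n^{j-r})=O(1/n)$, and
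\begin{equation}\label{cycle_shift}
Y_\ell((J+\bar u\bar v^T)D)-Y_\ell(JD)\to\tau_0^\ell/\ell\quad\text{in }L^2 .
\end{equation}

Finally, $Y_\ell$ is affine in each row, so $Y_\ell(A)$ is the conditional expectation of $Y_\ell((J+\bar u\bar v^T)D)$ given $J(I_n-P)$. By \eqref{cycle_shift}, it suffices to show that this conditioning changes $Y=Y_\ell(JD)$ by $o(1)$ in $L^2$. The derivative $\partial_{ij}Y$ in $J_{ij}$ is a sum over paths from $j$ to $i$. Hence $\E[\partial_{ij}Y\,\partial_{ij'}Y]=0$ for $j\ne j'$, and $\sum_i\E[(\partial_{ij}Y)^2]\le C$. The Poincar\'e inequality in the variable $JP$ gives
$$
\E\bigl[\Var(Y\mid J(I_n-P))\bigr]\le\frac{\sigma^2}n\sum_{i,j}P_{jj}\,\E[(\partial_{ij}Y)^2]\le\frac Cn. \qedhere
$$
\end{proof}

\subsection*{Why deterministic weights suffice}
At an equilibrium, $D_z$ depends on $J$, so Proposition~\ref{prop:det} does not apply to $M_z$ directly. On the right of \eqref{disintegration}, however, $z$ is an integration variable and $D_z$ is constant along the fiber. Once the tilt is cancelled, the law that remains is \eqref{fiber_law}. It differs from the original law by a perturbation of rank one.

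\section{Cancelling the tilt: two moments}\label{sec:moments}

Assumption~\ref{assumption} is in force in this section and the next. Fix $\eps\in(0,\Theta/2)$ and put
$$\cT=\cT(1/\log n),\qquad m_n=\int_{\cT}p(z)\,dz .$$
Let $\Q$ be the law of the pair $(z,J)$ in which $z$ has density $p/m_n$ on $\cT$ and, given $z$, the matrix $J$ has law $\P_z$. Call $(z,J)$ \emph{regular} if $z\in\cE\cap\cT$, every $z_i$ is at distance at least $e^{-n}$ from $K$, and
$$\|J\|\le4\sigma,\qquad|\det M_z|\ge e^{n(\Theta-\eps)} .$$

\begin{proposition}\label{prop:first}
We have $m_n\to1/|1-F'(q)|$ and $\Q(\text{regular})\to1$.
\end{proposition}
\begin{proof}
For $\xi\in\R^n$ let $H_\xi(t)=s(b\one+t\xi)$. If $\emp(\xi)\to N(0,1)$ in $W_2$, then $H_\xi$ and its almost everywhere derivative converge, locally uniformly on $(0,\infty)$, to $H(t)=\sigma F(t^2/\sigma^2)^{1/2}$ and to $H'$. At $t_*=\sigma\sqrt q$ we have $H(t_*)=t_*$ and $H'(t_*)=F'(q)\ne1$.

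The map $\xi(z)=(z-b\one)/s(z)$ has Jacobian determinant $s(z)^{-n}(1-H_{\xi(z)}'(s(z)))$. Its second factor tends to $1-F'(q)$ uniformly on $\cT$. A preimage of $\xi$ in $\cT$ has the form $b\one+t\xi$, where $t$ is a fixed point of $H_\xi$ near $t_*$. Since $t-H_\xi(t)$ is strictly monotone there, the map is injective on $\cT$ for large $n$. Changing variables gives
$$(|1-F'(q)|+o(1))\,m_n=\P(\xi\text{ has a preimage in }\cT).$$
For Gaussian $\xi$, the distance $W_2(\emp(\xi),N(0,1))$ is $O_P(n^{-1/4})$ by \cite[Theorem 1]{FG}, and so is $H_\xi(t_*)-t_*$. Thus $H_\xi$ has a fixed point $t=t_*+O_P(n^{-1/4})$, and $b\one+t\xi\in\cT$ with probability tending to one. This proves the first claim.

By Lemma~\ref{lemma:freezing}, some coordinate of $z$ is within $e^{-n}$ of $K$ with $\Q$-probability at most $Cn^5e^{-n}$. Uniformly on $\cT$ we have $\|u\|\to\sigma$, so \eqref{fiber_law} gives $\Q(\|J\|\le4\sigma)\to1$.

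For the determinant, let $N=I_n-uv^TD_z$. Uniformly on $\cT$,
$$\det N=1-v^TD_zu\to1-F'(q)\ne0,$$
so $N^{-1}$ has bounded norm. Under $\P_z$,
$$M_z=(I_n-J'B)N,\qquad B=\Pi D_zN^{-1}.$$
By orthogonal invariance of $J'$, the determinant of $I_n-J'B$ has the law of $\det(I_n-J'D)$, where $D$ is the diagonal matrix of singular values of $B$. The matrix $B$ has bounded norm and $B-D_z$ has rank at most two. Interlacing gives $\Theta(D)\to\Theta$, and Proposition~\ref{prop:det} applies.
\end{proof}

We turn to pairs. Let $\nu_2$ be the Gaussian law on $\R^2$ with marginals $\nu$ and covariance $\sigma^2a_*$, and let
$$\cA_\eta(z)=\{z':W_2(\emp(z,z'),\nu_2)\le\eta\}.$$

\begin{proposition}\label{prop:second}
We have
\begin{equation}\label{typical_pairs}
\limsup_{\eta\to0}\ \limsup_{n\to\infty}\ \sup_{z\in\cT}\ \E_z\sum_{z'\in\cE\cap\cA_\eta(z)}\frac1{|\det M_{z'}|}\le\frac1{|1-F'(q)|(1-\lambda)} .
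\end{equation}
For every $\eta>0$ there is $c>0$ such that, for large $n$,
\begin{equation}\label{atypical_pairs}
\sup_{z\in\cT}\ \E_z\Bigl[\sum_{z'\in(\cE\cap\cT)\setminus\cA_\eta(z)}\frac1{|\det M_{z'}|}\ ;\ (z,J)\text{ regular}\Bigr]\le e^{-cn}.
\end{equation}
\end{proposition}
\begin{proof}
Fix $z\in\cT$ and let $y=z-b\one$. All estimates below are uniform in $z$. For $z'\in\R^n$ define
$$
\hat\alpha(z')=\frac{\varphi(z)^T\varphi(z')}{\|\varphi(z)\|^2},\qquad
\hat s(z')=\frac{\sigma\|\Pi\varphi(z')\|}{\sqrt n},\qquad
\xi(z')=\frac{z'-b\one-\hat\alpha y}{\hat s},
$$
the last when $\hat s>0$. Under $\P_z$ we have $J\varphi(z')\sim N(\hat\alpha y,\hat s^2I_n)$. A second application of Lemma~\ref{lemma:disintegration} gives, for Borel $A\subset\{\hat s>0\}$,
\begin{equation}\label{pair_integral}
\E_z\sum_{z'\in\cE\cap A}\frac1{|\det M_{z'}|}\le\int_A\hat s^{-n}\gamma_n(\xi(z'))\,dz' .
\end{equation}
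If $(z,J)$ is regular and $z'\in\cE\cap\cT$, then $z'-b\one-\hat\alpha y=J\Pi\varphi(z')$. Together with Pythagoras' theorem, this gives
\begin{equation}\label{constraints}
\|z'-b\one-\hat\alpha y\|\le4\sqrt n\,\hat s,\qquad\hat\alpha^2q+\hat s^2/\sigma^2=q+o(1).
\end{equation}

For $\theta=(\alpha,s)$, let $H_\xi(\theta)$ now denote the value of $(\hat\alpha,\hat s)$ at $b\one+\alpha y+s\xi$. Suppose that $\emp(z,\xi)\to\nu\otimes N(0,1)$ in $W_2$. Then $H_\xi$ and its almost everywhere derivative converge, locally uniformly on $\{s>0\}$, to a $C^1$ map $H$ and to $\nabla H$. In the coordinates $(a,q')=(\alpha q,\alpha^2q+s^2/\sigma^2)$, the map $H$ is
$$(a,q')\longmapsto\bigl(\E[\varphi(Z)\varphi(Z')],\,F(q')\bigr),$$
where $Z'\sim N(b,\sigma^2q')$ is jointly Gaussian with $Z$, with covariance $\sigma^2a$. By Lemma~\ref{lemma:psi}, its only fixed point with $q'=q$ and $s>0$ is the point $\theta_*$ corresponding to $(a_*,q)$. The derivative is triangular in these coordinates, so
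\begin{equation}\label{triangular}
\det(I_2-\nabla H(\theta_*))=(1-\lambda)(1-F'(q))\ne0 .
\end{equation}

\emph{Step 1: typical pairs.}
The map $z'\mapsto\xi(z')$ has derivative $\hat s^{-1}(I_n-y\nabla\hat\alpha^T-\xi\nabla\hat s^T)$, with determinant
$$\hat s^{-n}\det\bigl(I_2-\nabla H_{\xi(z')}(\hat\alpha,\hat s)\bigr).$$
As $\eta\to0$, uniformly on $\cA_\eta(z)$, we have $(\hat\alpha,\hat s)\to\theta_*$ and $\emp(z,\xi(z'))\to\nu\otimes N(0,1)$. So the $2\times2$ determinant tends to \eqref{triangular}.

Also, on a small fixed ball around $\theta_*$, the derivative of $\theta-H_{\xi(z')}(\theta)$ stays close to one invertible matrix. This function is therefore injective on the ball. A preimage of $\xi$ in $\cA_\eta(z)$ is determined by a zero of this function in the ball, so $z'\mapsto\xi(z')$ is injective on $\cA_\eta(z)$ for small $\eta$. Changing variables in \eqref{pair_integral} proves \eqref{typical_pairs}.

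For \eqref{atypical_pairs} we only need to consider $z'\in\cT$ satisfying \eqref{constraints}. We split according to whether $\hat s$ exceeds a small constant $s_0$, chosen in Steps 3 and 4.

\emph{Step 2: $\hat s\ge s_0$ and $z'\notin\cA_\eta(z)$.}
Here $|\hat\alpha-1|\le3\hat s/s_0$, so Lemma~\ref{lemma:freezing} applies to \eqref{pair_integral}. For each $\theta$ we must bound the probability that $b\one+\alpha y+s\xi$ lies in the present region and $\|H_\xi(\theta)-\theta\|\le s/n$.

The function $\xi\mapsto W_2(\emp(z,\xi),\nu\otimes N(0,1))$ is $n^{-1/2}$-Lipschitz and tends to zero in probability. For any $\eta'>0$ it is therefore at most $\eta'$ outside an event of probability $e^{-cn}$. When it is at most $\eta'$, the conditions above and \eqref{constraints} make $\theta$ an approximate fixed point of $H$, with $s\ge s_0/2$ and $q'=q+o(1)$. By compactness, $\theta$ is as close to $\theta_*$ as we wish if $\eta'$ is small and $n$ is large. Then $b\one+\alpha y+s\xi\in\cA_\eta(z)$, a contradiction. This region contributes at most $Cn^4e^{-cn}$.

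\emph{Step 3: $\hat s<s_0$ and $\hat\alpha\ge0$.}
By \eqref{constraints}, $\hat\alpha$ is close to $1$. Let $r(\alpha)=\hat\alpha(b\one+\alpha y)$. Then $r(1)=1$, and for large $n$ the derivative $r'$ is close to $F'(q)\ne1$ on a small fixed interval around $1$. Hence $|\hat\alpha-r(\hat\alpha)|\ge c|\hat\alpha-1|$. Since $\varphi$ is Lipschitz, \eqref{constraints} also gives $|\hat\alpha-r(\hat\alpha)|\le C\hat s$. Thus, with $C$ independent of $s_0$,
\begin{equation}\label{near_diagonal}
|\hat\alpha-1|\le C\hat s,\qquad\|z'-z\|\le C\sqrt n\,\hat s .
\end{equation}

The term $z'=z$ contributes at most $e^{-n(\Theta-\eps)}$. If $z'\ne z$ is an equilibrium with $\|z'-z\|<e^{-n}$, regularity and Taylor's formula give $\|M_z(z'-z)\|\le C\|z'-z\|^2$. Regularity also gives $s_n(M_z)\ge|\det M_z|/\|M_z\|^{n-1}\ge C^{-n}$. So every other equilibrium is at distance at least $e^{-Cn}$ from $z$. By \eqref{near_diagonal} we may assume $\hat s\ge e^{-n^2}$.

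Lemma~\ref{lemma:freezing} now applies. It suffices to show, for $s\le2s_0$ and $|\alpha-1|\le Cs$, that
\begin{equation}\label{expansion}
\P\bigl(\sigma\|\Pi w\|\le(1+1/n)\sqrt n\bigr)\le e^{-cn},\qquad w=\varphi(b\one+\alpha y+s\xi)/s .
\end{equation}
The $w_i$ are independent with bounded variances, so
$$\E\|\Pi w\|^2\ge\sum_i(1-v_i^2)\Var w_i\ge\sum_i\Var w_i-C .$$
As $s_0\to0$, we have $\Var w_i\to\varphi'(z_i)^2$ uniformly over $z_i$ in any compact set disjoint from $K$. For small $s_0$ and large $n$ this gives $\sigma^2\E\|\Pi w\|^2\ge n(1+\chi)/2$. The function $\xi\mapsto\|\Pi w\|$ has the Lipschitz constant of $\varphi$. Since $\chi>1$, Gaussian concentration proves \eqref{expansion}.

\emph{Step 4: $\hat s<s_0$ and $\hat\alpha<0$.}
Now $\hat\alpha$ is close to $-1$. Both $\|z'-(2b\one-z)\|$ and $\|\varphi(z')+\varphi(z)\|$ are at most $(Cs_0+o(1))\sqrt n$. If $\varphi(b+\cdot)$ is not odd, then $\E[(\varphi(Z)+\varphi(2b-Z))^2]>0$, and the region is empty for small $s_0$ and large $n$.

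If $\varphi(b+\cdot)$ is odd, we may take $K$ symmetric about $b$. The reflection $z'\mapsto2b\one-z'$ then preserves $\cE$, $\cT$, $\hat s$ and $M_{z'}$, and it reverses the sign of $\hat\alpha$. The contribution is bounded by that of Step 3.
\end{proof}

Define the weighted count of regular equilibria and its normalized version,
$$\cZ_n=\sum_{z:\ (z,J)\text{ regular}}\frac1{|\det M_z|},\qquad L_n=\frac{\cZ_n}{m_n}.$$
For functions $h$ bounded uniformly in $n$, \eqref{disintegration} and Proposition~\ref{prop:first} give
\begin{equation}\label{change_of_measure}
\E[L_nh(J)]=\E_\Q[h(J)\,;\text{ regular}]=\E_\Q[h(J)]+o(1).
\end{equation}
The first equality also holds for $h=L_n$. Propositions~\ref{prop:first} and~\ref{prop:second} then give
\begin{equation}\label{second_moment}
\limsup_{n\to\infty}\E[L_n^2]\le\frac1{1-\lambda}=e^V .
\end{equation}

\section{Short cycles and the log-normal limit}\label{sec:cycles}

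We now construct a function of $J$ alone that accounts for all of \eqref{second_moment}. Fix an integer $T$, with $T=0$ if $a_*=0$. With $a_t$ from Lemma~\ref{lemma:psi}, let
$$f_t(x)=\E\bigl[\varphi(x+\sigma\sqrt{q-a_t}\,G)\bigr].$$
Starting from $x^0=0$, define
$$h^t=b\one+Jx^t,\qquad x^{t+1}=f_t(h^t).$$
Let $P_T$ be the orthogonal projection onto the span of $x^1,\dots,x^T$, and put
$$\bar D=\diag(f_T'(h^T)),\qquad A_T=J(I_n-P_T)\bar D,\qquad\lambda_T=\psi'(a_T).$$

\begin{proposition}\label{prop:shift}
Fix $k$. Let $Y=\sum_{\ell\le k}Y_\ell(A_T)$ and $V'=\sum_{\ell\le k}\lambda_T^\ell/\ell$. Then $Y$ converges in distribution to $N(0,V')$ under $\P$, and to $N(V',V')$ under $\Q$.
\end{proposition}
\begin{proof}
Let $\beta$ be a standard Brownian motion. Set
$$Z=b+\sigma\beta_q,\qquad Z_t=b+\sigma\beta_{a_t},\qquad X_0=0,\qquad X_{t+1}=f_t(Z_t).$$
The variable $X_{t+1}$ is the conditional expectation of $\varphi(Z)$ given $\beta$ up to time $a_t$. Hence, for $t'\le t$,
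\begin{equation}\label{gram}
\E[X_{t'}X_t]=a_{t'},\qquad\E[X_t\varphi(Z)]=a_t,\qquad\E[\varphi(Z)^2]=q .
\end{equation}
So the Gram matrix of $(\varphi(Z),X_1,\dots,X_t)$, multiplied by $\sigma^2$, is the covariance of $(Z,Z_1,\dots,Z_t)$. For $t\le T$ it is nonsingular, since $0<a_1<\dots<a_T<q$ when $T\ge1$.

We claim that under $\Q$ the empirical law of $(z_i,h_i^1,\dots,h_i^t)$ converges to the law of $(Z,Z_1,\dots,Z_t)$, in $W_2$ and in probability, for $t\le T$. The case $t=0$ holds because $z\in\cT$.

Assume the claim for $t$. Given $(z,h^1,\dots,h^t)$, the action of $J$ on the span of $\varphi(z),x^1,\dots,x^t$ is known. On the orthogonal complement $J$ still has its original Gaussian law, because each vector multiplied by $J$ was a function of the earlier data. Decompose $x^{t+1}$ along this span and its complement. Then $h^{t+1}-b\one$ is a linear combination of $z-b\one,h^1-b\one,\dots,h^t-b\one$, plus a multiple of an independent standard Gaussian vector. By the induction hypothesis and \eqref{gram}, the coefficients converge to those in the Gaussian regression of $Z_{t+1}$ on $(Z,Z_1,\dots,Z_t)$. The law of large numbers proves the claim for $t+1$. The same induction without $z$ applies under $\P$.

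Under both laws, therefore, $\sigma^2\tr[\bar D^2]/n\to\sigma^2\E[f_T'(Z_T)^2]=\lambda_T$ in probability. Under $\P$, condition on $(h^1,\dots,h^T)$ and apply Proposition~\ref{prop:cycles} with $P=P_T$ and $\bar u=\bar v=0$. Hypotheses that hold in probability suffice, by passing to subsequences.

Under $\Q$, condition on $(z,h^1,\dots,h^T)$ and take
$$\bar v=\frac{(I_n-P_T)\varphi(z)}{\|(I_n-P_T)\varphi(z)\|},\qquad\bar u=J\bar v,\qquad P=P_T+\bar v\bar v^T .$$
These are determined by the conditioning, and $A_T=(J(I_n-P)+\bar u\bar v^T)\bar D$. By \eqref{gram}, $\|P_T\varphi(z)-x^T\|=o_P(\sqrt n)$. Up to errors of norm $o_P(1)$, we thus have
$$\bar v=\frac{\varphi(z)-x^T}{\sqrt{n(q-a_T)}},\qquad\bar u=\frac{z-h^T}{\sqrt{n(q-a_T)}},$$
where the superscripts on $x^T$ and $h^T$ are iteration indices. Convergence in $W_2$ gives $\max_i|\bar v_i|\to0$, $\|\bar u\|\to\sigma$ and
$$
\bar v^T\bar D\bar u\to\frac{\E[(\varphi(Z)-X_T)\,f_T'(Z_T)\,(Z-Z_T)]}{q-a_T}
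=\sigma^2\E[\varphi'(Z)f_T'(Z_T)]=\lambda_T .
$$
The first equality is integration by parts in $Z-Z_T$, which is independent of $(X_T,Z_T)$. Proposition~\ref{prop:cycles} applies with $\tau_0=\lambda_0=\lambda_T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lognormal}]
Let $g(x)=\min\{e^{x-V'/2},R\}$ and $\Lambda=\exp(\sqrt{V'}G-V'/2)$. By \eqref{change_of_measure} and Proposition~\ref{prop:shift},
$$\E[L_ng(Y)]\to\E[\Lambda\min\{\Lambda,R\}],\qquad\E[g(Y)^2]\to\E[\min\{\Lambda,R\}^2].$$
Together with \eqref{second_moment}, this yields
$$\limsup_{n\to\infty}\E[(L_n-g(Y))^2]\le e^V-\E[\min\{\Lambda,R\}^2].$$
The right-hand side tends to $e^V-e^{V'}$ as $R\to\infty$. We can make $V'$ arbitrarily close to $V$ by taking $k$ large, and also $T$ large if $a_*>0$. Since $g(Y)$ converges in distribution to $\min\{\Lambda,R\}$, it follows that $L_n$ converges in distribution to $\exp(\sqrt VG-V/2)$.

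By \eqref{disintegration}, the equilibria in $\cT$ that are not regular have expected total weight at most $m_n\Q(\text{not regular})\to0$. Since $m_n\to1/|1-F'(q)|$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
The upper bound was proved in Section~\ref{sec:tilt}. The limit of $\cZ_n$ is almost surely positive, so $\P(\cZ_n\ge1/n)\to1$. Each term of $\cZ_n$ is at most $e^{-n(\Theta-\eps)}$. Hence, with probability tending to one, $|\cE\cap\cT|\ge e^{n(\Theta-\eps)}/n$. Finally, $\cT\subset\cT(\delta)$ for large $n$, and $\eps$ is arbitrarily small.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:geometry}]
(i) Draw independent regular equilibria with probabilities proportional to $1/|\det M_z|$. By \eqref{disintegration}, \eqref{atypical_pairs} and Markov's inequality, the following holds with probability tending to one over $J$: two draws $z,z'$ satisfy $z'\notin\cA_\eta(z)$ with probability at most $e^{-cn/2}$. By a union bound, some outcome of $\lceil e^{cn/5}\rceil$ draws contains no such pair. For small $\eta$ these draws are distinct, since $a_*<q$, and their overlaps are within $\eps$ of $a_*$.

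(ii) We first prove a deterministic claim. Given $R>1$, there are $k$ and $c>0$ with the following property. Any $n\times n$ matrix $A$ with
$$\|A\|\le R,\qquad|\det(I_n-A)|\ge e^{n\Theta/2},\qquad\max_{1\le j\le k}|\tr A^j|\le cn$$
has at least $cn$ eigenvalues with real part larger than $1$.

Otherwise, the spectral measures of a sequence of counterexamples have a weak limit $\varrho$ on $\{|\zeta|\le R,\ \operatorname{Re}\zeta\le1\}$ with $\int\zeta^jd\varrho=0$ for all $j\ge1$. Its potential $U(t)=\int\log|t-\zeta|\,d\varrho(\zeta)$ satisfies $U(1)\ge\Theta/2$, by upper semicontinuity. The moment conditions give $U(t)=\log t$ for $t>R$, hence for all $t>1$ by analyticity. But $U(1)\le U(t)$ for $t>1$, so $U(1)\le0$. This contradiction proves the claim.

The vertex count in the proof of Proposition~\ref{prop:cycles}, applied to closed walks, gives $\E[(\tr(J'D_z)^j)^2]=O(1)$. By \eqref{fiber_law}, it follows that $\tr(JD_z)^j=O_P(1)$ under $\Q$. So the trace condition for $A=JD_z$ has $\Q$-probability tending to one. By \eqref{disintegration}, discarding the equilibria that violate it changes $\cZ_n$ by $o(1)$ in $L^1$. The remaining ones are counted as in the proof of Theorem~\ref{thm:count}.
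\end{proof}

\section{Example I: Recurrent neural networks}\label{sec:neural}

Take $\varphi=\tanh$ and $b=0$. The next result places the transition in the typical number of equilibria exactly at the predicted onset of chaos, as proposed in \cite{WT}.

\begin{corollary}\label{cor:neural}
If $0<\sigma<1$, then $\P(\cE=\{0\})\to1$. If $\sigma>1$, then \eqref{mean_field} has a unique positive solution, and it satisfies Assumption~\ref{assumption}. In particular $\Theta>0$, and for every $\eps>0$,
$$\P\bigl(|\cE|\ge e^{n(\Theta-\eps)}\bigr)\to1 .$$
\end{corollary}
\begin{proof}
Let $\sigma>1$. The ratio $F(q)/q$ decreases strictly from $\sigma^2$ to $0$, so there is a unique positive solution. Since $|t\varphi'(t)|<|\varphi(t)|$ for $t\ne0$, we have $F'(q)<1$. In the proof of Lemma~\ref{lemma:psi}, $c_0=0$ because $\varphi$ is odd, and some $c_k$ with $k\ge2$ is nonzero because $\varphi$ is not linear. Hence $q\chi=\sum_kkc_k^2>\sum_kc_k^2=q$.

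Let $\sigma<1$. By \eqref{small_ball}, we may assume $\|J\|\le4\sigma$ and $\|(I_n-J)^{-1}\|\le n^3$. An equilibrium satisfies $(I_n-J)z=J(\varphi(z)-z)$, and $\|\varphi(z)-z\|\le\|z\|^3$. A nonzero equilibrium therefore has $\|z\|\ge cn^{-3/2}$. Since $\|z\|\le4\sigma\|\varphi(z)\|$, it lies in $A=\{e^{-n^2}\le s(z)\le\sigma\}$.

Apply Proposition~\ref{prop:upper} to this set. We have $\Theta(D_z)=0$ because $\sigma|\varphi'|\le1$. We also have $s(s\xi)\le\sigma s\|\xi\|/\sqrt n$, so the probability in that proposition is at most $\P(\sigma\|\xi\|\ge(1-1/n)\sqrt n)\le e^{-cn}$.
\end{proof}

\section{Example II: Lotka--Volterra ecosystems}\label{sec:LV}

Consider $n$ species whose abundances follow
\begin{equation}\label{LV}
\dot x_i=x_i\bigl(1-x_i-\mu\langle x\rangle+(Jx)_i\bigr),\qquad\langle x\rangle=\frac1n\sum_jx_j .
\end{equation}
An equilibrium $x\ge0$ is \emph{uninvadable} if the growth rate in parentheses is nonpositive for every $i$. Equivalently,
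\begin{equation}\label{uninvadable}
x=(r(x)\one+Jx)_+,\qquad r(x)=1-\mu\langle x\rangle .
\end{equation}
Its \emph{diversity} is the fraction of indices with $x_i>0$.

Let $w_0(\Delta)=\P(G+\Delta>0)$ and $w_k(\Delta)=\E[(G+\Delta)_+^k]$ for $k=1,2$. The function $w_2$ increases from $0$ to $1/2$ on $(-\infty,0]$. So for $\sigma>\sqrt2$ there is a unique $\Delta<0$ with $\sigma^2w_2(\Delta)=1$. The number $\kappa=w_0(\Delta)$ is the diversity given by the cavity method. The inequality $\mu>|\Delta|/w_1(\Delta)$ is the condition for the cavity abundances to be finite \cite{Bunin}.

\begin{corollary}\label{cor:LV}
Let $\sigma>\sqrt2$ and $\mu>|\Delta|/w_1(\Delta)$. Then
$$\Theta=\frac12\Bigl(\kappa\log(\sigma^2\kappa)-\kappa+\frac1{\sigma^2}\Bigr)$$
is positive. For every $\eps>0$ and all small enough $\delta>0$, with probability tending to one, the number of uninvadable equilibria of \eqref{LV} with diversity in $[\kappa-\delta,\kappa+\delta]$ lies between $e^{n(\Theta-\eps)}$ and $e^{n(\Theta+\eps)}$.
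\end{corollary}

This establishes the phase with exponentially many equilibria. It also gives the quenched complexity at the cavity diversity, where \cite{RosPRL} predicts that it agrees with the annealed one. As $\sigma\downarrow\sqrt2$, a Taylor expansion gives $\Theta\sim(\sigma-\sqrt2)^2/16$. Our lower bound on the total complexity thus has the quadratic order predicted in that paper.

\begin{proof}[Proof of Corollary~\ref{cor:LV}]
Take $\varphi(t)=t_+$, $b=-1$ and $q=(\sigma\Delta)^{-2}$. Then $Z=(G+\Delta)/|\Delta|$ and $F(q)=w_2(\Delta)/\Delta^2=q$. Integration by parts gives $F'(q)=\chi=\sigma^2\kappa$, as well as $w_2=w_0+\Delta w_1$. Since $\Delta<0$, we get $\chi>\sigma^2w_2(\Delta)=1$, so Assumption~\ref{assumption} holds. The maximum in \eqref{Theta} is attained at $\tau=\kappa-\sigma^{-2}$, which gives the stated $\Theta$.

Let $z\in\cE\cap\cT(\delta')$ with $\delta'$ small. Then $\langle z_+\rangle$ is close to $w_1(\Delta)/|\Delta|>1/\mu$. The vector
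$$x=\frac{z_+}{\mu\langle z_+\rangle-1}$$
solves \eqref{uninvadable} and has diversity within $\delta$ of $\kappa$. It determines $z$ through
\begin{equation}\label{rescaling}
z=(r(x)\one+Jx)/|r(x)| .
\end{equation}
Theorem~\ref{thm:count} gives the lower bound.

For the upper bound, \eqref{small_ball} and a union bound let us assume that $\|J\|\le4\sigma$ and that $\|(I-J_{SS})^{-1}\|\le e^n$ for every nonempty set $S$ of indices. A solution $x$ of \eqref{uninvadable} has nonempty support $S$ and satisfies $(I-J_{SS})x_S=r(x)\one$, so $r(x)\ne0$. The vector \eqref{rescaling} belongs to the set \eqref{equilibria} with $b=\operatorname{sign}r(x)$. The pair $(b,z)$ determines $x$, because $|r(x)|(b+\mu\langle z_+\rangle)=1$.

Moreover $(I-J_{SS})z_S=b\one$, so $(1+4\sigma)^{-1}\le\|z_+\|\le\sqrt ne^n$. Proposition~\ref{prop:upper} therefore applies for each of $b=\pm1$. The quantity $\Theta(D_z)$ is a continuous function of the diversity, equal to $\Theta$ at $\kappa$. Markov's inequality completes the proof.
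\end{proof}

\appendix
\section{Disintegration and Gaussian densities with varying parameters}

The first lemma is a weighted Kac--Rice formula \cite{AW}, and the counterpart for \eqref{equilibria} of the conditional law in \cite[Lemma A.3]{Bellec}. We include a proof because $\varphi$ need not be differentiable.

\begin{lemma}[Disintegration over affine fibers]\label{lemma:disintegration}
Let $J=J_0+J'\Pi_0$, where $J_0$ is deterministic, $\Pi_0$ is a deterministic orthogonal projection and $J'$ has iid $N(0,\sigma^2/n)$ entries. Let $O=\{z:\Pi_0\varphi(z)\ne0\}$. For $z\in O$, let $p_0(z)$ be the density of $J\varphi(z)$ at $z-b\one$. For every Borel $h\ge0$,
$$
\E\sum_{z\in\cE\cap O}h(z,J)=\int_Op_0(z)\,\E\bigl[h(z,J)\,|\det M_z|\bigm|J\varphi(z)=z-b\one\bigr]\,dz,
$$
where the conditional law is the affine Gaussian one. In particular, almost surely every $z\in\cE\cap O$ has $\det M_z\ne0$ and no coordinate in $K$.
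\end{lemma}
\begin{proof}
Choose an orthonormal basis of the range of $\Pi_0$. Partition $O$ according to the first basis vector $e$ with $e^T\varphi(z)\ne0$, and consider one piece. Condition on $\tilde J=J(I_n-ee^T)$. A point $z$ of the piece is an equilibrium exactly when
$$Je=\Phi(z)\coloneqq\frac{z-b\one-\tilde J\varphi(z)}{e^T\varphi(z)} .$$
The map $\Phi$ is locally Lipschitz on $\{e^T\varphi(z)\ne0\}$. Its derivative is almost everywhere $M_z/(e^T\varphi(z))$, with $M_z$ evaluated at $J=\tilde J+\Phi(z)e^T$.

Let $\rho$ be the density of $Je$, which is independent of $\tilde J$. By the area formula for Lipschitz maps \cite[Section 3.3]{EG}, the conditional expectation of the sum over the piece is the integral over the piece of
$$h(z,J)\,|\det M_z|\ \frac{\rho(\Phi(z))}{|e^T\varphi(z)|^n}.$$
The last fraction is the conditional density of $J\varphi(z)$ at $z-b\one$ given $\tilde J$. Averaging over $\tilde J$ and applying Bayes' rule gives the formula. For the last claim, let $h$ be the indicator that $\det M_z=0$ or some $z_i\in K$.
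\end{proof}

\begin{lemma}[Freezing the parameters]\label{lemma:freezing}
Let $\|y\|\le C_0\sqrt n$. Let $\hat\alpha,\hat s$ be Borel functions on $A\subset\R^n$, and put $\xi(z)=(z-b\one-\hat\alpha y)/\hat s$. Assume that on $A$,
$$e^{-n^2}\le\hat s\le e^{n^2},\qquad|\hat\alpha-1|\le C_0\hat s,\qquad\|\xi(z)\|\le4\sqrt n .$$
Then, with $\zeta=b\one+\alpha y+s\xi$ and a constant $C$ depending only on $C_0$,
$$
\int_A\hat s^{-n}\gamma_n(\xi(z))\,dz\le Cn^4\sup_{\alpha\in\R,\,s>0}\P\Bigl(\zeta\in A,\ |\hat\alpha(\zeta)-\alpha|+|\hat s(\zeta)-s|\le\frac sn\Bigr).
$$
\end{lemma}
\begin{proof}
Round $\log\hat s$ to a multiple $\log s$ of $1/(4n)$. Then round $\hat\alpha-1$ to a multiple $\alpha-1$ of $s/(4n)$. This divides $A$ into at most $Cn^4$ cells, and on each cell $|\hat\alpha-\alpha|+|\hat s-s|\le s/n$.

On a cell, the vector $\xi_0=(z-b\one-\alpha y)/s$ is within $C/\sqrt n$ of $\xi(z)$. Hence $\|\xi_0\|^2\le\|\xi(z)\|^2+C$. Also $(s/\hat s)^n\le C$. The integrand is therefore at most $Cs^{-n}\gamma_n(\xi_0)$, which is $C$ times the density of $\zeta$ at $z$. Integrate over each cell and sum.
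\end{proof}

\end{document}
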